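\documentclass[11pt]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title[The size of the Evans--Krylov exponent]{The size of the Evans--Krylov exponent for concave elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the best exponent $\alpha_*$ in the $C^{2,\alpha}$ regularity of concave equations $F(D^2u)=0$ in $\R^n$ with ellipticity ratio $\kappa$. For $n\geq6$ and $\kappa\geq2$ we prove that $\kappa^{-Cn}\leq\alpha_*\leq C\kappa^{-cn}$, with absolute constants. Thus the exponent is polynomial in the ellipticity and exponential in the dimension. The lower bound holds in every dimension, and the a priori estimate behind it uses only the maximum principle, with no Krylov--Safonov theory. We also show that the exponential decay in the dimension occurs for Pucci's equation with any $\kappa>1$, whose solutions therefore need not be $C^{2,1}$.
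\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the H\"older exponent of the second derivatives of solutions to
\begin{align}\label{eq}
F(D^2u)=0\text{ in $B_1\subset\R^n$},
\end{align}
where $n\geq2$, $F$ is concave, $F(0)=0$ and, for symmetric matrices $H$ and $X\geq0$,
\begin{align}\label{ell}
\lambda\tr X\leq F(H+X)-F(H)\leq\Lambda\tr X.
\end{align}
We set
\begin{align*}
\kappa:=\frac\Lambda\lambda,\qquad \omega=\omega(\kappa):=\frac{(1+\kappa)^2}{4\kappa}.
\end{align*}
Let $\alpha_*(n,\kappa)$ be the supremum of those $\alpha\in(0,1]$ such that all viscosity solutions of all these equations belong to $C^{2,\alpha}_{loc}$.

These are the Bellman equations for a diffusion whose covariance is chosen by a controller. The dimension counts the state variables and $\kappa$ measures how much the available covariances differ. Either may be large in applications.

That $\alpha_*>0$ is the theorem of L. Evans \cite{E} and N. Krylov \cite{K}; see also \cite{CC} and the later proof by L. Caffarelli and L. Silvestre \cite{CS10}. These proofs rest on the weak Harnack inequality of N. Krylov and M. Safonov \cite{KS}, and give an $\alpha$ which is exponentially small in the reciprocal of the weak Harnack exponent. C. Mooney \cite{M} obtained a version of that theory with exponents polynomial in $\kappa$. However, $|x|^{1-(n-1)\kappa}$ solves a linear equation with ellipticity ratio $\kappa$ away from the origin. For large $\kappa$ the weak Harnack exponent is therefore at most of order $1/\kappa$, and the Harnack constant is at least exponential in $n\kappa$. Better bounds are available in the plane \cite{N} and under Cordes-type conditions \cite{Co}. For $n\geq3$ we know of no earlier lower bound for $\alpha_*$ which is polynomial in $\kappa$, nor of one which is a single exponential in $n$.

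The optimal regularity for \eqref{eq} is a well known open problem, see \cite[Section 4.5]{FRRO}. For the minimum of two linear operators in the plane, solutions are $C^{2,1}$ by the work of L. Caffarelli, D. De Silva and O. Savin \cite{CDS}. Recently X. Fern\'andez-Real \cite{FR} constructed homogeneous solutions of finite Bellman equations with non-Lipschitz Hessian, showing that $\alpha_*$ can be less than one. His paper singles out the optimal exponent as a central open question.

Our starting point is the non-local theory of L. Caffarelli and L. Silvestre \cite{CS11}, in the non-symmetric form given by H. Chang-Lara and G. D\'avila \cite{CD}; see also J. Serra \cite{S}. By concavity and translation invariance, an average of translates of $u$, minus $u$, is a subsolution. In particular so is the integral $w_A$ of
\begin{align*}
\delta u(x;y):=u(x+y)-u(x)-Du(x)\cdot y
\end{align*}
over an arbitrary set $A$ of increments. Optimizing in $A$ produces a positive part $P$, and ellipticity compares it with the negative part $N$. In those works the subsolutions are then fed into the weak Harnack inequality.

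We use the same non-local quantities for the local equation, but we let the average move. We take the harmonic measure of a ball and regard its center, its radius and its pole as independent variables. The resulting function satisfies a degenerate elliptic inequality in $2n+1$ variables, so the maximum principle carries information from infinitesimal balls to balls of definite size. This bounds $P$, with polynomial constants, at a point where a suitable convex function of $D^2u$ is almost maximal. To pass from $P$ to $N$ we only need constant coefficient operators. The only exponential loss comes from comparing two Gaussian measures.

The main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $n\geq2$ and $\kappa\geq1$,
\begin{align}\label{bounds}
n^{-C}\omega^{-Cn}\leq\alpha_*(n,\kappa)\leq C\sqrt n\,\omega^{-(n-5)/4}.
\end{align}
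Moreover, with $\alpha=n^{-C}\omega^{-Cn}$, every bounded viscosity solution of \eqref{eq} satisfies
\begin{align}\label{estimate}
\|D^2u\|_{L^\infty(B_{1/2})}+[D^2u]_{C^\alpha(B_{1/2})}\leq C(n\kappa)^4\|u\|_{L^\infty(B_1)}.
\end{align}
\end{theorem}

For $n\geq6$, \eqref{bounds} says that $\log(1/\alpha_*)$ is comparable to $n\log\omega$, up to an additive $O(\log n)$. If $\kappa\geq2$ this reads $\kappa^{-Cn}\leq\alpha_*\leq C\kappa^{-cn}$. If $\kappa\leq2$ the governing quantity is $n(\kappa-1)^2$. We do not identify the best constant in front of $n\log\omega$, and for $n\leq5$ only the lower bound carries information.

The upper bound comes from a minimum of two linear operators. The decay in the dimension also takes place for the extremal operator $\cM^-(H):=\lambda\tr H^+-\Lambda\tr H^-$.

\begin{theorem}\label{pucci}
For each $\kappa>1$ there are $c>0$ and $n_0$ such that, for $n\geq n_0$, the equation $\cM^-(D^2u)=0$ has a non-zero viscosity solution in $\R^n$ which is homogeneous of degree $2+\alpha$, with $0<\alpha\leq e^{-cn}$. In particular this solution is not $C^{2,1}$.
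\end{theorem}

Section \ref{prelim} fixes the class of solutions and collects some elementary tools. In Section \ref{equations} we derive the inequality for harmonic replacements and the corresponding maximum principle. Section \ref{extremal} applies it at an almost extremal point. In Section \ref{further} we deduce the decay of the oscillation of $D^2u$, and with it \eqref{estimate}. The examples are built in Section \ref{examples}.

\section{Preliminaries and Classical Solutions}\label{prelim}

We write $X:Y=\tr(XY)$ and $|X|^2=X:X$ for symmetric matrices. Dividing $F$ by $\lambda$ we assume that $(\lambda,\Lambda)=(1,\kappa)$. Unless stated otherwise, $C$ is an absolute constant which may change from line to line. We abbreviate
\begin{align*}
J:=n\omega^n\geq2.
\end{align*}
Since $1+\kappa\leq4\omega$, any absolute constant and any fixed power of $n\kappa$ are bounded by $J^C$.

\subsection{Classical solutions}

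The equation enters through the following condition.

\begin{definition}
A function $u\in C^2(\Omega)$ belongs to $S_\kappa(\Omega)$ if for each $x\in\Omega$ there is a symmetric matrix $a(x)$, with $I\leq a(x)\leq\kappa I$, such that
\begin{align}\label{S}
a(x):\big(D^2u(x')-D^2u(x)\big)\geq0\text{ for every $x'\in\Omega$}.
\end{align}
\end{definition}

We fix one such choice of $a$. No regularity of $a$ will be needed.

\begin{property}\label{inv}
The following hold.
\begin{enumerate}
\item A $C^2$ solution of \eqref{eq} belongs to $S_\kappa(B_1)$. It also satisfies $a_0:D^2u\geq0$ for a constant matrix $I\leq a_0\leq\kappa I$.
\item The class $S_\kappa$ is preserved by translations, dilations, multiplication by positive constants and addition of quadratic polynomials.
\item If $u\in S_\kappa$ and $T$ is symmetric with $\theta I\leq T^2\leq I$, $\theta>0$, then $u(T\,\cdot)\in S_{\kappa/\theta}$.
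\end{enumerate}
\end{property}

\begin{proof}
For (1), take supergradients of $F$ at $D^2u(x)$ and at $0$; they lie between $I$ and $\kappa I$ by \eqref{ell}. Part (2) is immediate. For (3), use $T^{-1}a(Tx)T^{-1}$.
\end{proof}

\subsection{Previous Results}

We use two qualitative facts about viscosity solutions. First, viscosity solutions of \eqref{eq} are $C^2$ \cite[Theorem 6.6]{CC}. This serves only to apply our a priori estimate to them. Second, a $C^{1,1}_{loc}$ function which solves \eqref{eq} almost everywhere is a viscosity solution \cite{L}.

Let $G_r\geq0$ be the Green function of $-\Delta$ in $B_r$. Green functions increase with the domain, and for continuous $f$,
\begin{align}\label{green}
\int_{B_r}G_r(z,\zeta)\,d\zeta=\frac{r^2-|z|^2}{2n},\qquad
\int_{B_r}G_r(0,\zeta)f(\zeta)\,d\zeta=\int_0^r\frac tn\fint_{B_t}f\,dt.
\end{align}

\subsection{Gaussian averages}

Let $g_\Sigma$ be the centered Gaussian density with covariance $\Sigma$. For $U\in C^2_c(\R^n)$,
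\begin{align}\label{heat}
\int U(x+y)g_\Sigma(y)\,dy-U(x)=\frac12\int_0^1\!\!\int\Sigma:D^2U(x+y)\,g_{t\Sigma}(y)\,dy\,dt.
\end{align}
If $\Sigma\leq\kappa I$, then $\int|y|^2g_\Sigma\leq n\kappa$ and $\int|y|^6g_\Sigma\leq15(n\kappa)^3$.

\begin{lemma}\label{gauss}
Let $I\leq\Sigma\leq\Sigma'\leq\kappa I$, $|x|\leq1$ and $0\leq f(y)\leq|y|^2$. Then
\begin{align*}
\int f(x+y)g_\Sigma(y)\,dy\leq J^C\Big(\int fg_{\Sigma'}\Big)^{1/4}.
\end{align*}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the square of the left hand side is at most
\begin{align*}
\int f^2g_{\Sigma'}\cdot\int\frac{g_\Sigma(y-x)^2}{g_{\Sigma'}(y)}\,dy.
\end{align*}
The first factor is at most $(\int fg_{\Sigma'})^{1/2}(\int|y|^6g_{\Sigma'})^{1/2}$. For the second, choose linear coordinates in which $\Sigma'=I$ and $\Sigma$ is diagonal, with entries $t_i\in[1/\kappa,1]$. The point $x$ becomes some $\xi$ with $|\xi|\leq1$, and the integral equals
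\begin{align*}
\prod_{i=1}^n\frac{\exp\big(\xi_i^2/(2-t_i)\big)}{\sqrt{t_i(2-t_i)}}\leq e\Big(\frac{\kappa^2}{2\kappa-1}\Big)^{n/2}\leq e\,\omega^{2n}.
\end{align*}
The last step follows from $\kappa^2/(2\kappa-1)\leq1+(\kappa-1)^2/\kappa=1+4(\omega-1)\leq\omega^4$.
\end{proof}

\section{Equations for harmonic replacements by concavity and translation invariance}\label{equations}

Throughout this section $u\in S_\kappa(B_1)$. We call $w$ a \emph{subsolution} if it is a uniform limit, on $\overline B_{1/2}$, of $C^2$ functions $w_k$ with $a(x):D^2w_k(x)\geq0$. The first property is the local counterpart of the inequality for $w_A$ in \cite{CD}.

\begin{property}\label{wA}
For every measurable $A\subset B_{1/4}$, the function $x\mapsto\int_A\delta u(x;y)\,dy$ is a subsolution.
\end{property}

\begin{proof}
It is the uniform limit, as $t\searrow0$, of
\begin{align*}
\int_A\Big(u(x+y)-u(x)+\frac{u(x-ty)-u(x)}t\Big)dy.
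\end{align*}
These functions are $C^2$ and satisfy the required inequality by \eqref{S}.
\end{proof}

For $z\in\R^n$ and $h>0$ let $r:=\sqrt{|z|^2+h}$. Denote by $\cH v(z,h)$ the value at $z$ of the harmonic function in $B_r$ which agrees with $v$ on $\partial B_r$. It is an average of $v$ against a probability measure.

\begin{lemma}\label{commute}
If $v\in C^2(B_R)$, then for $h>0$ and $|z|^2+h<R^2$,
\begin{align*}
(\Delta_z+4h\,\partial_h^2)\,\cH v=\cH(\Delta v).
\end{align*}
\end{lemma}

\begin{proof}
Suppose first that $v=|z|^{2j}p(z)$, where $p$ is a homogeneous harmonic polynomial of degree $k$. Then $\cH v=(|z|^2+h)^jp(z)$. With $\beta:=2jn+4jk+4j(j-1)$, a direct computation gives
\begin{align*}
(\Delta_z+4h\,\partial_h^2)\,\cH v=\beta(|z|^2+h)^{j-1}p(z),\qquad\Delta v=\beta|z|^{2j-2}p(z).
\end{align*}
The identity holds for such $v$, and these span all polynomials.

In general, $\cH v(z,h)$ is the integral over $\theta\in\partial B_1$ of $v(r\theta)$ against the Poisson kernel of $B_1$ with pole $z/r$. This kernel is smooth in $(z,h)$ for $h>0$. Hence both sides pass to the limit when $v$ is approximated by polynomials in $C^2_{loc}$.
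\end{proof}

With $h=\tau^2$ the operator becomes $\Delta_z+\partial_\tau^2-\tau^{-1}\partial_\tau$, the formal endpoint of order two of the extension in \cite{CS07}. In one dimension the identity is related to the determinants of Karlin and McGregor \cite{KM} for three particles. Spending part of the ellipticity on auxiliary variables, as we do next, is in the spirit of Ishii and Lions \cite{IL}.

Fix a symmetric matrix $0\leq T\leq I$ and let $M:=T^2$. Consider
\begin{align*}
(b,z)\in\cD:=\{|b|^2+|z|^2\leq1/25\}\subset\R^{2n},\qquad0<h\leq1/25,
\end{align*}
and write $x:=b+Tz$. Note that $b+T\overline B_r\subset B_{1/2}$. We define
\begin{align}\label{Z}
\begin{aligned}
Z(b,z,h)&:=\frac{2n}h\Big(\cH[u(b+T\,\cdot)](z,h)-u(x)\Big)\\
&=\frac{2n}h\int_{B_r}G_r(z,\zeta)\,M:D^2u(b+T\zeta)\,d\zeta.
\end{aligned}
\end{align}
By \eqref{green}, $Z$ is an average of $M:D^2u$. In particular it is bounded, and $Z(0,0,h)\to M:D^2u(0)$ as $h\searrow0$. Since $a\geq I\geq M$, the following operator is degenerate elliptic:
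\begin{align*}
\cL:=\Delta_z+4h\,\partial_h^2+(a(x)-M):D^2_b.
\end{align*}

\begin{corollary}\label{subZ}
We have $\cL(hZ)\geq0$.
\end{corollary}

\begin{proof}
Let $X:=\cH[(D^2u)(b+T\,\cdot)](z,h)-D^2u(x)$. Differentiating under the average gives $D_b^2(hZ)=2nX$. Lemma \ref{commute} gives $(\Delta_z+4h\,\partial_h^2)(hZ)=2n\,M:X$. Therefore $\cL(hZ)=2n\,a(x):X$, which is non-negative by \eqref{S}.
\end{proof}

The next lemma takes the place of the weak Harnack inequality.

\begin{lemma}[Maximum principle]\label{mp}
Let $w$ be a subsolution, $K\geq0$, $\rho\in(0,1/25]$ and $V(b,z,h):=KZ(b,z,h)+w(b+Tz)$. Suppose that, for some $\ell_0\in\R$ and $\ell_1\geq0$,
\begin{align*}
V\leq\ell_0\text{ on $\cD\times\{\rho\}$},\qquad V\leq\ell_0+\ell_1\text{ on $\cD\times(0,\rho]$}.
\end{align*}
Then
\begin{align*}
K\,M:D^2u(0)+w(0)\leq\ell_0+13n\kappa\rho\,\ell_1.
\end{align*}
\end{lemma}

\begin{proof}
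By approximation we may assume that $w$ is $C^2$ with $a:D^2w\geq0$, and that $\ell_1>0$. Consider
\begin{align*}
\Theta:=h\Big(V-\ell_0-25\ell_1(|b|^2+|z|^2)-13n\kappa\ell_1(\rho-h)\Big).
\end{align*}
It extends continuously by zero to $h=0$, and $\Theta\leq0$ on the boundary of $\cD\times[0,\rho]$. We have $\cL h=0$, $\cL h^2=8h$ and
\begin{align*}
\cL\big(h\,w(b+Tz)\big)&=h\,a(x):D^2w(x)\geq0,\\
\cL\big(h(|b|^2+|z|^2)\big)&=h\big(2n+2\tr(a(x)-M)\big)\leq4n\kappa h.
\end{align*}
Together with Corollary \ref{subZ}, this yields $\cL\Theta\geq(104-100)n\kappa\ell_1h>0$. So $\Theta$ has no interior maximum, and $\Theta\leq0$ everywhere. Set $b=z=0$, divide by $h$ and let $h\searrow0$.
\end{proof}

A first consequence is a form of the classical $C^{1,1}$ estimate (compare \cite[Chapter 9]{CC}) with explicit constants.

\begin{corollary}\label{C11}
Let $u\in S_\kappa(B_R(x_0))$ satisfy $a_0:D^2u\geq0$ for a constant matrix $I\leq a_0\leq\kappa I$. Then
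\begin{align*}
|D^2u(x_0)|\leq\frac{C(n\kappa)^4}{R^2}\|u\|_{L^\infty(B_R(x_0))}+\frac1{100}\|D^2u\|_{L^\infty(B_R(x_0))}.
\end{align*}
\end{corollary}

\begin{proof}
We may take $B_R(x_0)=B_1$ and assume the norms are finite. Given a unit vector $\nu$, apply Lemma \ref{mp} with $T=\nu\otimes\nu$, $K=1$ and $w=0$. The two expressions in \eqref{Z} allow us to take $\ell_0=4n\|u\|_\infty/\rho$ and $\ell_1=\|D^2u\|_\infty$. Hence $H:=D^2u(0)$ satisfies $H\leq\eta I$, where
\begin{align*}
\eta:=\frac{4n}\rho\|u\|_\infty+13n\kappa\rho\|D^2u\|_\infty.
\end{align*}
From $a_0:H\geq0$ we get $\tr H^-\leq\kappa\tr H^+$, so that $|H|\leq2n\kappa\eta$. Now choose $\rho=1/(2600n^2\kappa^2)$.
\end{proof}

\section{Estimate for $u$ at an almost extremal point}\label{extremal}

In this section we assume that $u\in S_\kappa(B_1)$ and that, for some $\e>0$,
\begin{align}
\label{H1}&u(0)=0,\qquad Du(0)=0,\qquad D^2u(0)=0,\\
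\label{H2}&|D^2u|\leq1\quad\text{and}\quad\Delta u+\frac1{2n}|D^2u|^2\leq\e\quad\text{in $B_1$}.
\end{align}
In particular $\delta u(0;y)=u(y)$ and $|u(y)|\leq|y|^2/2$. The roles of $P$ and $N$ are thus played by averages of $u^+$ and $u^-$. We begin with $P$.

\begin{lemma}\label{P}
For every $\rho\in(0,1]$,
\begin{align*}
\fint_{B_\rho}u^+\leq15n\kappa\big(\rho^3+\e^{2/3}\big).
\end{align*}
\end{lemma}

\begin{proof}
If $\rho\geq1/25$ or $\rho\leq\e^{1/3}$, this follows from $|u(y)|\leq|y|^2/2$. Otherwise let $A:=\{u>0\}\cap B_\rho$ and
\begin{align*}
w_A(x):=\frac1{\rho^2|B_\rho|}\int_A\delta u(x;y)\,dy.
\end{align*}
This is a subsolution by Property \ref{wA}, and $w_A(0)=\rho^{-2}\fint_{B_\rho}u^+$. We compare it with the function $Z$ corresponding to $T=I$.

\textbf{Step 1:} A bound for $w_A$ by the Hessian.

Fix $x\in B_{1/2}$ and let $q(t):=\fint_{B_t(x)}|D^2u|\leq1$. By Taylor's formula,
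\begin{align*}
w_A(x)\leq\fint_{B_\rho}\int_0^1|D^2u(x+\tau y)|\,d\tau\,dy=\frac1\rho\int_0^\rho q(t)\,dt\leq1.
\end{align*}
For $t\geq\rho^2$ we have $q\leq\rho+q^2/\rho\leq\rho+tq^2/\rho^3$. Using $q\leq1$ for $t<\rho^2$, we obtain
\begin{align}\label{step1}
w_A(x)\leq2\rho+\frac1{\rho^4}\int_0^\rho t\,q(t)^2\,dt.
\end{align}

\textbf{Step 2:} A bound for the Hessian by $Z$.

Let $(b,z)\in\cD$, $h=\rho$ and $x=b+z$. Since $r-|z|=\rho/(r+|z|)\geq\rho$, we have $B_\rho(z)\subset B_r$. The function $f:=\e-\Delta u$ satisfies $f\geq|D^2u|^2/(2n)$ by \eqref{H2}. The monotonicity of the Green function, \eqref{green} and Jensen's inequality give
\begin{align}\label{step2}
\e-Z(b,z,\rho)\geq\frac{2n}\rho\int_0^\rho\frac tn\fint_{B_t(x)}f\,dt\geq\frac1{n\rho}\int_0^\rho t\,q(t)^2\,dt.
\end{align}

\textbf{Step 3:} Conclusion.

Let $K:=n\rho^{-3}$. By \eqref{step1} and \eqref{step2}, $KZ+w_A\leq2\rho+K\e$ when $h=\rho$. For all $h\in(0,\rho]$ we have $Z\leq\e$ and $w_A\leq1$. Lemma \ref{mp} applies with $\ell_0=2\rho+K\e$ and $\ell_1=1$. As $\Delta u(0)=0$, it gives
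\begin{align*}
w_A(0)\leq2\rho+n\e\rho^{-3}+13n\kappa\rho.
\end{align*}
Multiply by $\rho^2$ and use that $\e/\rho\leq\e^{2/3}$.
\end{proof}

Next we control $N$ by $P$ and recover a pointwise bound.

\begin{lemma}\label{flat}
There is an absolute constant $C_0$ with the following property. If $s:=J^{-C_0}$ and $\e\leq s^5$, then
\begin{align*}
|D^2u|\leq\frac1{20}\text{ in $B_{s/2}$}.
\end{align*}
\end{lemma}

\begin{proof}
Take $C_0\geq2$, so that $s\leq1/4$. The constants $C$ below do not depend on $C_0$. Let $\chi$ be a standard radial cutoff, with $0\leq\chi\leq1$, equal to one in $B_{1/2}$ and supported in $B_{3/4}$. Set
\begin{align*}
U(y):=s^{-2}(\chi u)(sy),\qquad a_0:=a(0).
\end{align*}
Then $|U(y)|\leq|y|^2/2$ and $|D^2U|\leq C\sqrt n$ in $\R^n$. By \eqref{S}, \eqref{H1} and \eqref{H2},
\begin{align*}
a_0:D^2U\geq0\quad\text{and}\quad\Delta U\leq\e\quad\text{in $B_{1/(2s)}$}.
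\end{align*}
For $\Sigma\leq\kappa I$, the mass of $g_\Sigma$ outside $B_{1/(4s)}$ is at most $16n\kappa s^2$. Hence \eqref{heat} yields, for $|x|\leq1$,
\begin{align}
\label{mv1}U(x)&\leq\int U(x+y)g_{a_0}(y)\,dy+J^Cs^2,\\
\label{mv2}U(x)&\geq\int U(x+y)g_I(y)\,dy-J^Cs^2.
\end{align}

\textbf{Step 1:} $U\leq J^Cs^{1/4}$ in $B_1$.

For every $R>0$,
\begin{align*}
\fint_{B_R}U^+\leq15n\kappa\,s\,(R^3+1).
\end{align*}
This follows from Lemma \ref{P} if $sR\leq1$, and from $|U(y)|\leq|y|^2/2$ otherwise. The density $g_{\kappa I}$ is radial and decreasing, so it is a mixture of the uniform densities on the balls $B_R$, with respect to some probability measure $\pi(dR)$. Moreover
\begin{align*}
\int R^3\,\pi(dR)=\frac{n+3}n\int|y|^3g_{\kappa I}\leq C(n\kappa)^{3/2}.
\end{align*}
Thus $\int U^+g_{\kappa I}\leq J^Cs$. By Lemma \ref{gauss} with $(\Sigma,\Sigma')=(a_0,\kappa I)$,
\begin{align}\label{plus}
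\int U^+(x+y)g_{a_0}(y)\,dy\leq J^Cs^{1/4}\text{ for $|x|\leq1$}.
\end{align}
The claim now follows from \eqref{mv1}.

\textbf{Step 2:} $U\geq-J^Cs^{1/16}$ in $B_1$.

Since $U(0)=0$, \eqref{mv1} and \eqref{plus} at $x=0$ give
\begin{align*}
\int U^-g_{a_0}\leq\int U^+g_{a_0}+J^Cs^2\leq J^Cs^{1/4}.
\end{align*}
By Lemma \ref{gauss} with $(\Sigma,\Sigma')=(I,a_0)$, we get $\int U^-(x+y)g_I(y)\,dy\leq J^Cs^{1/16}$ for $|x|\leq1$. The claim follows from \eqref{mv2}.

\textbf{Step 3:} The bound for the Hessian.

In $B_1$ we have $U\in S_\kappa$, $a_0:D^2U\geq0$ and $|D^2U|\leq1$. Corollary \ref{C11}, applied in balls of radius $1/2$, gives
\begin{align*}
|D^2U|\leq J^Cs^{1/16}+\frac1{100}\text{ in $B_{1/2}$}.
\end{align*}
As $J\geq2$, the right hand side is at most $1/20$ once $C_0$ is a large absolute constant.
\end{proof}

\section{Further regularity}\label{further}

We now show that the hypotheses of Section \ref{extremal} are met at some scale. The maximum of a bounded function over shrinking balls is monotone, so it cannot drop by a definite amount at every scale. We apply this to a small uniformly convex perturbation of the Laplacian.

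\begin{lemma}[Decay of oscillation]\label{osc}
There is $\varrho=\varrho(n,\kappa)\in(0,1/2)$, with $\log(1/\varrho)\leq J^C$, such that the following holds. If $u\in S_\kappa(B_1)$ and $|D^2u|\leq1$ in $B_1$, then for some symmetric matrix $H_0$,
\begin{align*}
|D^2u-H_0|\leq\frac12\text{ in $B_\varrho$}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\kappa':=\frac{n+1}{n-1}\kappa$. We have $\omega(t\kappa)\leq t\,\omega(\kappa)$ for $t\geq1$, and $(\frac{n+1}{n-1})^n\leq9$. Therefore $n\,\omega(\kappa')^n\leq9J$, and the number $s$ given by Lemma \ref{flat} for the class $S_{\kappa'}$ satisfies $s\geq J^{-C}$. Set
\begin{align*}
k_0:=\lceil ns^{-5}\rceil,\qquad R_k:=(s/16)^k,\qquad\varrho:=R_{k_0+1}.
\end{align*}
Then $\log(1/\varrho)\leq J^C$.

Consider
\begin{align*}
\Psi(H):=\tr H+\frac1{2n}|H|^2,\qquad\Psi_k:=\max_{\overline B_{R_k}}\Psi(D^2u).
\end{align*}
The sequence $(\Psi_k)_{k\geq1}$ is non-increasing and lies in $[-n,n]$. So there is $k\in\{1,\dots,k_0\}$ with $\Psi_k-\Psi_{k+1}\leq2n/k_0\leq2s^5$. Let $x_0\in\overline B_{R_{k+1}}$ be a point where $\Psi_{k+1}$ is attained, and define
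\begin{align*}
H_0:=D^2u(x_0),\qquad M:=\frac{nI+H_0}{n+1},\qquad T:=M^{1/2},\qquad R:=\frac{R_k}2.
\end{align*}
Note that $\frac{n-1}{n+1}I\leq M\leq I$. In $B_R(x_0)\subset B_{R_k}$ we have $\Psi(D^2u)-\Psi(H_0)\leq2s^5$. Expanding $\Psi$ about $H_0$ and multiplying by $n/(n+1)$, we obtain
\begin{align}\label{exposed}
M:(D^2u-H_0)+\frac1{2(n+1)}|D^2u-H_0|^2\leq2s^5\text{ in $B_R(x_0)$}.
\end{align}

Let $Q$ be the second order Taylor polynomial of $u$ at $x_0$, and let
\begin{align*}
v(x):=\frac{(u-Q)(x_0+RTx)}{2R^2}.
\end{align*}
By Property \ref{inv}, $v\in S_{\kappa'}(B_1)$, and $v$ satisfies \eqref{H1}. At corresponding points $D^2v=\frac12T(D^2u-H_0)T$. Since $I/3\leq M\leq I$,
\begin{align*}
2|D^2v|\leq|D^2u-H_0|\leq6|D^2v|.
\end{align*}
Hence $|D^2v|\leq1$, and \eqref{exposed} gives $\Delta v+\frac1{n+1}|D^2v|^2\leq s^5$. This implies \eqref{H2} with $\e=s^5$.

By Lemma \ref{flat}, $|D^2u-H_0|\leq6/20$ in $x_0+RTB_{s/2}$. This set contains the ball centered at $x_0$ of radius $sR_k/8=2R_{k+1}$. It therefore contains $B_{R_{k+1}}\supset B_\varrho$.
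\end{proof}

\begin{proof}[Proof of \eqref{estimate} and of the lower bound in Theorem \ref{main}]
The solution is $C^2$, so Property \ref{inv}(1) applies. Let $d(x):=7/8-|x|$ and $E:=\sup_{B_{7/8}}d^2|D^2u|<\infty$. Corollary \ref{C11} in the balls $B_{d(x)/2}(x)$ gives
\begin{align*}
E\leq C(n\kappa)^4\|u\|_{L^\infty(B_1)}+\frac4{100}E.
\end{align*}
Consequently $E_0:=\|D^2u\|_{L^\infty(B_{3/4})}\leq C(n\kappa)^4\|u\|_{L^\infty(B_1)}$.

Fix $x\in B_{1/2}$. By Property \ref{inv}(2), Lemma \ref{osc} can be iterated starting from $B_{1/4}(x)$. It produces matrices $H_j$ such that $|D^2u-H_j|\leq2^{-j}E_0$ in $B_{\varrho^j/4}(x)$ for all $j\geq0$. Thus, for $x'\in B_{1/2}$,
\begin{align*}
|D^2u(x')-D^2u(x)|\leq16E_0|x'-x|^\alpha,\qquad\alpha:=\frac{\log2}{\log(1/\varrho)}.
\end{align*}
Finally, $\alpha\geq J^{-C}=n^{-C}\omega^{-Cn}$.
\end{proof}

\section{Solutions with a small exponent}\label{examples}

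Adding a dummy variable if $n$ is odd, we work in $\R^{2m}$ with $m=\lfloor n/2\rfloor$, and write $x=(x',x'')\in\R^m\times\R^m$. Both examples are homogeneous and invariant under the exchange of $x'$ and $x''$. They can be thought of as regularizations of
\begin{align*}
\min\big\{\kappa|x''|^2-|x'|^2,\ \kappa|x'|^2-|x''|^2\big\}.
\end{align*}

\subsection{Two linear operators}

Singular homogeneous solutions of finite Bellman equations were constructed in \cite{FR}. Our purpose here is to obtain the rate in $n$ and $\kappa$. Let
\begin{align*}
L_1:=\kappa\Delta_{x'}+\Delta_{x''},\qquad L_2:=\Delta_{x'}+\kappa\Delta_{x''}.
\end{align*}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Since $1-m/2\leq(5-n)/4$, it suffices to prove that $\alpha_*\leq C\sqrt m\,\omega^{1-m/2}$. We may assume that the right hand side is less than one. Taking $C\geq2$, this forces $m\geq3$. It also forces $\kappa\geq1+2/m$, because otherwise $\omega^{m/2}\leq(1+m^{-2})^{m/2}\leq2$.

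\textbf{Step 1:} A positive solution in the cone $\{|x'|>|x''|\}$.

The substitution $x'=\sqrt\kappa\,\xi$ turns $L_1$ into the Laplacian. It turns the cone into
\begin{align*}
\tau:=\frac{|\xi|^2}{|\xi|^2+|x''|^2}>\tau_0:=\frac1{1+\kappa}.
\end{align*}
The cross section $\{\tau>\tau_0\}$ is a smooth connected domain of the unit sphere. Write its first Dirichlet eigenvalue as $\alpha(\alpha+2m-2)$, with $\alpha>0$. The first eigenfunction gives a function $v$, homogeneous of degree $\alpha$, which is positive and $L_1$-harmonic in the cone and vanishes elsewhere. As the eigenvalue is simple, $v$ depends only on $|x'|$ and $|x''|$.

On the sphere, $|\nabla\tau|^2=4\tau(1-\tau)$. Under the normalized surface measure, $\tau$ has density $c_m(4\tau(1-\tau))^{m/2-1}$ on $(0,1)$, with $c_m\leq C\sqrt m$. Also $4\tau_0(1-\tau_0)=1/\omega$.

Let $\tau_1:=(1+1/m)\tau_0\leq1/2$. We test the Rayleigh quotient with the function of $\tau$ which is zero below $\tau_0$, one above $\tau_1$ and affine in between. Its mean square is at least $1/2$, so
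\begin{align*}
\alpha(2m-2)\leq2c_m\frac m{\tau_0}\Big(\frac{1+1/m}\omega\Big)^{m/2}.
\end{align*}
Since $1/\tau_0\leq4\omega$, we get $\alpha\leq C\sqrt m\,\omega^{1-m/2}<1$.

\textbf{Step 2:} The solution.

Let $\tilde v(x',x''):=v(x'',x')$. By Green's formula and the symmetries of $v$, the distribution $L_1v$ is a constant multiple of $|x|^{\alpha-1}$ times the surface measure on $\{|x'|=|x''|\}$. There is no contribution at the origin, as the degree $\alpha-2$ exceeds $-2m$. This measure is invariant under the exchange of $x'$ and $x''$. Hence
\begin{align*}
L_1v=L_2\tilde v\text{ in $\R^{2m}$}.
\end{align*}

There is a function $u\in C^2(\R^{2m})$, homogeneous of degree $2+\alpha$, with $L_2u=v$. Indeed, after a linear change of variables this amounts to inverting $\Delta_{S^{2m-1}}+(2+\alpha)(2m+\alpha)$ on a Lipschitz function. This is possible because $2+\alpha$ is not an integer, and the result is $C^2$ by the Schauder estimates.

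The continuous function $L_1u-\tilde v$ is $L_2$-harmonic in the sense of distributions, hence smooth. It is homogeneous of degree $\alpha\in(0,1)$, so it vanishes. Therefore
\begin{align*}
\min\{L_1u,L_2u\}=\min\{\tilde v,v\}=0\text{ in $\R^{2m}$}.
\end{align*}
This is an equation of the form \eqref{eq}. Since $L_2u=v$, the function $u$ is not $C^{2,\alpha'}$ at the origin for any $\alpha'>\alpha$.
\end{proof}

\subsection{The extremal operator}

From now on $\kappa>1$ is fixed, constants may depend on $\kappa$, and $m$ is large depending on $\kappa$. Let $\mu(\ell):=\min\{\ell,\kappa\ell\}$, so that $\cM^-(H)$ is the sum of $\mu$ over the eigenvalues of $H$.

\begin{proof}[Proof of Theorem \ref{pucci}]
We reduce the equation to a first order ODE and then select the homogeneity by shooting.

\textbf{Step 1:} The ODE.

Let $\gamma\in[0,1]$. In $\{0<|x''|\leq|x'|\}$ we look for
\begin{align}\label{ansatz}
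u=\frac12|x'|^{2+2\gamma}f(t),\qquad t:=\frac{|x''|^2}{|x'|^2}\in(0,1],
\end{align}
with $f'>0$. Put
\begin{align*}
w:=(1+\gamma)\frac f{f'}-t,\qquad y:=-\frac{tf''}{f'}.
\end{align*}
The matrix $D^2u/(|x'|^{2\gamma}f')$ has the eigenvalues $w$ and $1$ in the directions tangent to the two spheres, each with multiplicity $m-1$. On the plane of the two radial directions it equals
\begin{align*}
X:=\begin{pmatrix}w&0\\0&1\end{pmatrix}
+2\gamma\begin{pmatrix}w-t&\sqrt t\\\sqrt t&0\end{pmatrix}
-2y\begin{pmatrix}t&-\sqrt t\\-\sqrt t&1\end{pmatrix}.
\end{align*}
So the equation reads
\begin{align}\label{alg}
(m-1)(1+\mu(w))+\cM^-(X)=0.
\end{align}

The last matrix in $X$ is non-negative with trace $1+t$. Hence the left hand side of \eqref{alg} is decreasing in $y$, with slopes in $[-4\kappa,-2]$. Thus \eqref{alg} defines a locally Lipschitz function $y=y(t,w,\gamma)$.

Let $\xi:=w+1/\kappa$. At $y=0$ the left hand side of \eqref{alg} is $m(1+\mu(w))+O(\gamma(1+|\xi|))$, and $1+\mu(w)$ lies between $\xi$ and $\kappa\xi$. So there are $c_1,C_1>0$ such that, for $m$ large,
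\begin{align}\label{y}
\begin{aligned}
&|y|\leq C_1(m|\xi|+\gamma),\\
&y\sign\xi\geq c_1m|\xi|\quad\text{if }|\xi|\geq\eta:=C_1\gamma/m.
\end{aligned}
\end{align}
Differentiating the definition of $w$ leads to the problem
\begin{align}\label{ode}
w'=\gamma+\frac{t+w}t\,y(t,w,\gamma),\qquad w(1)=1.
\end{align}
The condition at $t=1$ says that the normal derivative of $u$ vanishes on $\{|x'|=|x''|\}$.

\textbf{Step 2:} Two trapping regions.

We solve \eqref{ode} backwards from $t=1$, for $\gamma\in[0,\gamma_0]$. Here $\gamma_0:=e^{-c_0m}$, and $c_0>0$ is chosen in Step 3. Since $w'>0$ wherever $w=1$, we have $w\leq1$. The solution thus either exists on $(0,1]$ or tends to $-\infty$.

Let $t_1:=1/(2\kappa)$ and $\beta:=1/(4\kappa)$, so that $\eta<\beta$ for $m$ large. If $t\leq t_1$ and $\xi\leq\beta$, then $t+w\leq-\beta$. By \eqref{y}, for $t\leq t_1$,
\begin{align}\label{repel}
\xi'\leq\gamma-\frac{cm\xi}t\ \text{ if $\eta\leq\xi\leq\beta$},\qquad
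\xi'\geq\frac{cm|\xi|}t\ \text{ if $\xi\leq-\eta$}.
\end{align}
Also $w'>0$ wherever $w=-2$. Hence, as $t$ decreases, a trajectory cannot leave either of the disjoint relatively open regions
\begin{align*}
\Omega_+:=\{t<t_1,\ \xi>\beta\},\qquad\Omega_-:=\{t<t_1,\ \xi<-\beta\}\cup\{w<-2\}.
\end{align*}
Let $\Gamma_\pm$ be the set of $\gamma\in[0,\gamma_0]$ whose trajectory enters $\Omega_\pm$. These two sets are disjoint and, by continuous dependence, relatively open.

\textbf{Step 3:} $0\in\Gamma_+$ and $\gamma_0\in\Gamma_-$.

If $\gamma=0$, then $\eta=0$ and $\xi\equiv0$ solves the differential equation. So our trajectory has $\xi>0$ on $(0,1]$. If $\xi\leq\beta$ held on all of $(0,t_1)$, then \eqref{repel} would give $(\log\xi)'\leq-cm/t$, and $\xi\to\infty$ as $t\searrow0$. Therefore $0\in\Gamma_+$.

Now let $\gamma=\gamma_0$. We may assume that the solution exists on $(0,1]$, since otherwise it enters $\Omega_-$. Set $t_2:=(1+1/\kappa)/2$. For $t\in[t_2,1]$ and $\xi\geq\eta$ we have $t+w\geq t_2-1/\kappa>0$, and so $\xi'\geq c_2m\xi$ for some $c_2>0$. Fix $c_0:=c_2(1-t_2)/2$. If $\xi\geq\eta$ held on all of $[t_2,1]$, we would get $\xi(t_2)\leq2e^{-2c_0m}<\eta$. Thus $\xi<\eta$ somewhere in $[t_2,1]$. Since $\xi'>0$ when $\xi=\eta$ and $t\geq1/\kappa$, it follows that $\xi(1/\kappa)\leq\eta$.

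Consider the rectangle where $|\xi|\leq\eta$ and $1/\kappa-m^{-1/2}\leq t\leq1/\kappa$. There $|y|\leq C\gamma_0$ and $|t+w|\leq2m^{-1/2}$, so $\xi'\geq\gamma_0/2$. As $\gamma_0m^{-1/2}/2>2\eta$ for $m$ large, we must have $\xi\leq-\eta$ at some $t\leq1/\kappa$.

In the region $\{t\leq1/\kappa,\ \xi\leq-\eta\}$ both $t+w$ and $y$ are negative, so $\xi'>0$. The trajectory stays there as $t$ decreases, and \eqref{repel} then gives $\xi\to-\infty$. Therefore $\gamma_0\in\Gamma_-$.

\textbf{Step 4:} The solution.

By connectedness, some $\gamma\in(0,\gamma_0)$ belongs to neither set. Its trajectory exists on $(0,1]$, with $-2\leq w\leq1$, and $t+w\leq-\beta$ for $t<t_1$. By \eqref{y}, $y$ is bounded along it. Define
\begin{align*}
B(t):=\exp\Big(\int_t^1\frac{y(\tau,w(\tau),\gamma)}\tau\,d\tau\Big),\qquad f:=\frac{(t+w)B}{1+\gamma}.
\end{align*}
Equation \eqref{ode} gives $f'=B>0$, so $f$ has the prescribed $w$ and $y$. For $t<t_1$ we have $|f'|\leq2|f|/\beta$. Hence $f$ and $f'$ are bounded on $(0,1]$.

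Define $u$ by \eqref{ansatz} and extend it by $u(x',x'')=u(x'',x')$. Because $w(1)=1$, it is $C^1$ across $\{|x'|=|x''|\}\setminus\{0\}$. Away from this cone and from the subspaces $\{x'=0\}$ and $\{x''=0\}$, it is a $C^2$ solution. There, by Step 1, $|x|^{-2\gamma}|D^2u|$ is bounded. The two subspaces have codimension $m\geq2$, so $u$ extends to a $C^{1,1}_{loc}$ function on $\R^{2m}$. It solves the equation almost everywhere, hence in the viscosity sense. It is non-zero and homogeneous of degree $2+\alpha$, where $0<\alpha=2\gamma<2e^{-c_0m}\leq e^{-cn}$.
\end{proof}

\end{document}
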